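\documentclass[12pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bj}{\mathbf{j}}
\newtheorem{observation}{Observation}
\renewenvironment{proof}{\noindent\emph{Proof.}}{\hfill$\Box$\medskip}

\title{New Upper and Lower Bounds for the Kinetic Euclidean Minimum Spanning Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
This paper studies the \textit{Euclidean minimum spanning tree} (EMST) of $n$ points that move in $\R^d$, for any fixed $d\ge2$, along polynomial trajectories of bounded degree.

\vspace{5pt}
We prove that the EMST changes $O(n^{5/2+\eps})$ times, and $O(n^{67/27+\eps})$ times if the motion is linear. The best previous exponents were $8/3$ in general and, by a recent result of Chan and Zheng, $71/27$ for linear motion.

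\vspace{5pt}
We also construct $n$ linearly moving points in the plane whose EMST changes $n^2\,2^{\Omega(\log^{2/3}n)}$ times. Hence no bound of the form $O(n^2\log^c n)$ holds.

\vspace{5pt}
Finally, we maintain the EMST in total expected time $O(n^{11/4+\eps})$, or in subcubic total expected time with linear space. The planar structure of Rahmati, Abam, King, Whitesides, and Zarei has a slightly supercubic time bound.
\end{abstract}

\section{Introduction}
A \textit{kinetic data structure} (KDS), in the sense of Basch, Guibas, and Hershberger~\cite{BGH}, keeps track of an attribute of moving objects. Its cost is at least the number of times the attribute changes. For the closest pair and the nearest neighbor graph, this number is nearly quadratic in the worst case. For the Euclidean minimum spanning tree (EMST), its order of growth is unknown.

Let $P$ be a set of $n$ points in $\R^d$ whose coordinates are polynomials in the time $t$ of degree at most $s$. Both $d\ge2$ and $s\ge1$ are constants, and the motion is \textit{linear} if $s=1$. The \textit{weight} of an edge is its squared length, a polynomial of degree at most $2s$. We assume \textit{general position}: at any time at most one pair of weights is equal, and that pair has different derivatives. A change to the EMST is then a \textit{swap}, in which one edge replaces another of the same weight. Throughout, $\eps>0$ is an arbitrarily small constant, and we absorb constant multiples of $\eps$ into $\eps$.

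Rahmati, Abam, King, Whitesides, and Zarei~\cite{RAKWZ} gave a KDS for the planar EMST with a nearly cubic number of events. They asked for a tight bound on the number of swaps, and for a subcubic KDS in $\R^d$. We improve both bounds on the number of swaps, and we maintain the EMST in subcubic total time.

\subsection{Our Approach}
Plot the weights as curves over the time axis. The tree edges trace \textit{concave chains} along these curves, and the swaps are the vertices of the chains. The previous upper bounds cut the curves into pseudo-segments and then let every piece interact with every other. We divide the chains into small independent groups first. For this we lift the curves to $\R^3$ by their slopes, as in~\cite{ESZ,SZ}, and apply polynomial partitioning. Aronov and Sharir~\cite{AS} counted the sheets of the partitioning surface below a point in order to eliminate depth cycles. We use that count as a potential along each chain, much as Gusfield~\cite{Gus} used slope ranks for linear weights.

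For the lower bound, we build min-max formulas of lines with many breakpoints. Such formulas correspond to series-parallel graphs, which Eppstein~\cite{Epp} used for parametric spanning trees. A first construction adapts the copy-and-double idea of T\'oth's bound for $k$-sets~\cite{Toth}. A second one multiplies the gains of two formulas by means of the integer grid with many point-line incidences~\cite{Ele}. We then draw the graph in a thin strip with stationary points. A lattice of moving points passes through the strip and replays all the swaps almost $n$ times.

\subsection{KDS Framework}
A KDS knows the current \textit{flight plan} of each point. It schedules \textit{events}, the times at which it must update itself. It is \textit{compact} if it uses near-linear space, \textit{responsive} if an event takes polylogarithmic time, and \textit{local} if a new flight plan affects only a polylogarithmic part of it.

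Our structures compute swaps ahead of time, in batches. Batching can make the number of events small for trivial reasons, so we compare structures by their \textit{total processing time}. As usual, operations on polynomials of constant degree take constant time.

\subsection{Other Related Work}
\paragraph{Changes to the EMST.}
Katoh, Tokuyama, and Iwano~\cite{KTI} proved a bound of $O(n^32^{\alpha(n)})$ for linear motion. Chan~\cite{Chan} obtained the first subcubic bound. If any $m$ weight curves can be cut into $O(m^{\rho+\eps})$ pseudo-segments, his argument gives the exponent $1+2(\rho+1)/3$. This is $8/3$ for $\rho=3/2$, a value established by Marcus and Tardos~\cite{MT} for parabolas and by Sharir and Zahl~\cite{SZ} for all degrees. Chan and Zheng~\cite{CZ} recently proved $\rho=13/9$ for parabolas, and deduced $O(n^{71/27+\eps})$ for linear motion. A lower bound of $\Omega(n^2)$ comes from sliding one row of points past another. We know of no earlier superquadratic bound.

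\paragraph{Parametric Spanning Trees and Levels.}
In a sparse graph with $m$ edges and linear weights, the worst-case number of swaps is $O(m^{4/3})$, by Dey~\cite{Dey}, and $\Omega(m\log m)$, by Eppstein~\cite{Epp}. For quadratic weights the best bound was $O(m^{44/27+\eps})$~\cite{CZ}. The smaller exponents $3/2$~\cite{Chan2} and $40/27$~\cite{CZ} were known for a single level in an arrangement of parabolas.

\paragraph{Kinetic EMST.}
Agarwal, Eppstein, Guibas, and Henzinger~\cite{AEGH} maintain a minimum spanning tree under linear weights in about $n^{2/3}$ time per swap. The planar KDS of~\cite{RAKWZ} uses linear space and total time $O(n^3\beta_{2s+2}^2(n)\log^2n)$. Here $n\beta_s(n)$ is the maximum length of a Davenport-Schinzel sequence of order $s$ on $n$ symbols, and $\beta_s(n)=O(n^\eps)$.

\subsection{Main Contributions and Results}
\paragraph{Upper Bound.}
The EMST undergoes $O(n^{5/2+\eps})$ swaps, and $O(n^{67/27+\eps})$ swaps for linear motion (Theorem~\ref{thm:upper}). Thus the new bound for arbitrary degree is smaller than the previous bound for degree one. For any graph with $m$ edges we obtain $O(m^{3/2+\eps})$ swaps for polynomial weights, and $O(m^{40/27+\eps})$ for quadratic weights.

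\paragraph{Lower Bound.}
Linear motion in the plane can cause $n^22^{\Omega(\log^{2/3}n)}$ swaps (Theorem~\ref{thm:lower}). The proof also raises Eppstein's bound for sparse graphs with linear weights to $m2^{\Omega(\log^{2/3}m)}$.

\paragraph{Kinetic EMST.}
In every fixed dimension, the EMST can be maintained in total expected time $O(n^{11/4+\eps})$ with $O(n^{3/2+\eps})$ space, or in subcubic total expected time with $O(n)$ space (Theorem~\ref{thm:kds}). These structures are randomized, and they are neither responsive nor local.

Table~\ref{tab} lists the old and new bounds.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|}\hline
quantity & previous bound & this paper\\\hline\hline
swaps, degree $s$ & $O(n^{8/3+\eps})$ \cite{Chan,SZ} & $O(n^{5/2+\eps})$\\\hline
swaps, linear motion & $O(n^{71/27+\eps})$ \cite{CZ} & $O(n^{67/27+\eps})$\\\hline
swaps, lower bound & $\Omega(n^2)$ & $n^22^{\Omega(\log^{2/3}n)}$\\\hline
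total processing time & $O(n^{3+\eps})$, $d=2$ \cite{RAKWZ} & $O(n^{11/4+\eps})$ expected\\\hline
\end{tabular}
\vspace{6pt}
\caption{Bounds for the EMST of $n$ moving points.}\label{tab}
\end{table}

\subsection{Organization}
Section~\ref{sec:pre} collects the known results that we use. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the upper and lower bounds, and are independent of each other. Section~\ref{sec:kds} gives the data structures, and Section~\ref{sec:open} discusses what remains open.

\section{Preliminaries}\label{sec:pre}
A \textit{curve} is the graph of a polynomial in $t$ of degree at most a constant $\sigma$. Sets of curves are in general position, as above. An \textit{arc} is the part of a curve over an open interval. At a crossing, the \textit{steeper} curve is the one with the larger derivative. Arcs are \textit{pseudo-segments} if any two meet at most once. Graphs of continuous functions on $\R$ are \textit{pseudo-lines} if any two meet exactly once and cross there. We write $[k]=\{0,\dots,k-1\}$.

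\begin{theorem}{\rm\cite{Guth,AAEZ}}\label{thm:guth}
For $\mu$ algebraic curves of bounded degree in $\R^3$ and $D\ge1$, there is a nonzero polynomial $f$ of degree at most $D$ such that the complement of its zero set $Z(f)$ has $O(D^3)$ connected components, each meeting $O(\mu/D^2)$ of the curves. For constant $D$, it can be found in $O(\mu)$ expected time.
\end{theorem}

\begin{theorem}{\rm\cite{CZ}}\label{thm:cz}
Any $m$ parabolas can be cut into $O(m^{13/9+\eps})$ pseudo-segments.
\end{theorem}

The \textit{wedge} of a crossing of two pseudo-lines is the set of points strictly above one of them and strictly below the other. Two crossings form a \textit{diamond} if each lies in the wedge of the other.

\begin{theorem}\label{thm:pseudo}
(a) {\rm\cite{Chan}} Any $z$ pseudo-segments can be cut into $O(z\log z)$ pieces that extend to a set of pseudo-lines.
(b) {\rm\cite{TT,SS}} Any $v\ge4z$ crossings among $z$ pseudo-lines form $\Omega(v^3/z^2)$ diamonds.
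\end{theorem}

The next theorem is used only in Section~\ref{sec:kds}. A \textit{trapezoid} is an open region bounded by at most two vertical lines and two curves.

\begin{theorem}\label{thm:tools}
(a) {\rm\cite{Cla}} The vertical decomposition of $r$ random curves out of $m$, within a given trapezoid, has $O(r^2)$ trapezoids. With probability at least $1/2$, each of them meets $O((m/r)\log r)$ of the curves.
(b) {\rm\cite{AMS,MP}} A set of $n$ ranked points in $\R^D$, with $D$ constant, can be stored in $O(n)$ space, in $O(n^{1+\eps})$ expected time, so that the point of least rank in a semialgebraic query set of constant complexity is found in $O(n^{1-1/D+\eps})$ time.
\end{theorem}

Partition $\R^d\setminus\{0\}$ into $O(1)$ polyhedral cones of angular diameter less than $\pi/3$. The \textit{Yao graph}~\cite{Yao} joins each $p\in P$ to its nearest point in each cone translated to $p$. The following reduction goes back to~\cite{KTI}.

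\begin{lemma}\label{lem:epoch}
The Yao graph changes $O(n^{2+\eps})$ times. The time axis splits into $O(n^{1+\eps})$ intervals, called epochs, in each of which the EMST is the minimum spanning tree of a fixed graph with $O(n)$ edges.
\end{lemma}
\begin{proof}
A point lies in a given cone of $p$ during $O(1)$ intervals. So the neighbor of $p$ in that cone follows the lower envelope of $O(n)$ partial polynomials of degree at most $2s$, which has $O(n\beta_{2s+2}(n))$ pieces~\cite{SA}.

If $q'$ is closer to $p$ than $q$ is, and lies in the same cone, then $pq$ is the longest side of the triangle $pqq'$. Hence the Yao graph contains the EMST. End an epoch as soon as $n$ changes to the Yao graph have occurred in it, and take all edges that appear during the epoch.
\end{proof}

\section{Upper Bound on the Number of Changes}\label{sec:upper}
We first restate the problem in terms of chains. Next we split the chains into groups that use few curves each, and then we treat parabolas separately.

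\subsection{Concave Chains}
A \textit{concave chain} is the graph of a continuous function on an open interval that consists of finitely many pieces of curves and that, at each breakpoint, passes from the steeper curve to the other one. The breakpoints are its \textit{vertices}. Chains are \textit{disjoint} if no two share an arc; they may cross.

\begin{observation}\label{obs:chains}
The swaps of a minimum spanning forest of a graph with $m$ edges are the vertices of at most $m$ disjoint concave chains on the weight curves.
\end{observation}

To see this, put a token on each forest edge, and at a swap move the token from the leaving edge to the entering edge. The leaving edge is the steeper one.

A \textit{bundle} consists of non-overlapping arcs and of disjoint concave chains, such that each piece of a chain lies on one of the arcs and each vertex is a crossing of two of the arcs. Its \textit{size} is the number of arcs plus the number of chains. To \textit{cut} a bundle at a point is to remove the point from all its arcs and chains. This increases the size by at most four.

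\subsection{Splitting a Bundle}
\begin{lemma}\label{lem:split}
There is a constant $C=C(\sigma)\ge2$ such that the following holds for every integer $D\ge1$. Consider non-overlapping arcs on at most $\mu$ curves. After cutting them at $O_D(\mu)$ points, we can give each arc a height in $\{0,\dots,2D\}$, and place some of the arcs in at most $CD^3$ disjoint classes, so that
\begin{itemize}
\item[(i)] the arcs of each class lie on at most $C\mu/D^2$ curves;
\item[(ii)] wherever two arcs cross, either the steeper one has the larger height, or they have equal heights and belong to the same class.
\end{itemize}
\end{lemma}
\begin{proof}
Lift each curve $w$ to $\{(t,w(t),w'(t)):t\in\R\}$, and let $f(t,y,z)$ be the polynomial of Theorem~\ref{thm:guth}. Let $Y$ be the set of points $(t,y)$ at which $f(t,y,\cdot)$ vanishes identically. It lies in the zero set of a nonzero bivariate polynomial of degree at most $D$. That zero set contains at most $D$ of the curves and meets each other curve $O(D)$ times. Therefore $Y$ contains $O(D\mu)$ crossings.

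Put $\chi(t,y,z)=0$ if $(t,y)\in Y$, and otherwise put
\[
\chi(t,y,z)=\#\{z'<z: f(t,y,z')=0\}+\#\{z'\le z:f(t,y,z')=0\}.
\]
The level sets of $\chi$ are semialgebraic, with complexity bounded in terms of $D$. So $\chi$ has $O_D(1)$ discontinuities along each lifted curve. We cut at these discontinuities, at the isolated intersections of each lifted curve with $Z(f)$, and at the crossings in $Y$. Now $\chi$ is constant on the lift of each arc, and we call its value the height of the arc. The lift lies either in $Z(f)$ or in one component of the complement. Each component defines a class, and (i) follows.

Suppose two arcs cross at $(t,y)$ with slopes $z_1>z_2$. Since $(t,y)\notin Y$, we have $\chi(t,y,z_1)\ge\chi(t,y,z_2)$, with equality only if $f(t,y,\cdot)$ has no root in $[z_2,z_1]$. In that case a vertical segment that avoids $Z(f)$ joins the two lifts, which proves (ii).
\end{proof}

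\begin{lemma}\label{lem:rec}
Consider at most $m$ disjoint concave chains on $m$ curves. Let $1\le\mu\le m$ and $M=m(m/\mu)^{1/2+\eps}$. All but $O(M)$ of the vertices belong to a collection of bundles of total size $O(M)$, each of which lies on at most $\mu$ curves. Arcs of different bundles do not overlap.
\end{lemma}
\begin{proof}
Take a bundle of size $z$ on at most $\mu'$ curves, and apply Lemma~\ref{lem:split}, cutting the chains along with the arcs. By (ii), the height never increases along a resulting chain. Cut each chain, but not the arcs, at the at most $2D$ vertices where its height drops. The size is now at most $3Dz+A\mu'$, where $A$ depends only on $D$ and $\sigma$. This quantity also bounds the number of vertices lost. By (ii) again, a chain that still has a vertex lies within one class. We make each class, with its chains, a new bundle, and discard the rest.

Start with the whole curves and repeat this step. At depth $j$ there are at most $(CD^3)^j$ bundles, each on at most $m(C/D^2)^j$ curves. Their total size $z_j$ satisfies $z_0\le2m$ and
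\[
z_{j+1}\le3Dz_j+A(C^2D)^jm .
\]
Since $3D+1\le C^2D$, induction gives $z_j\le(A+2)(C^2D)^jm$. The numbers of lost vertices obey the same geometric bound. Choose the constant $D$ so large that $C^2D\le(D^2/C)^{1/2+\eps}$, and stop at the first $j$ with $m(C/D^2)^j\le\mu$. Then $(C^2D)^jm=O(M)$.
\end{proof}

A bundle on one curve has no vertices. Taking $\mu=1$ therefore gives the following.

\begin{corollary}\label{cor:chains}
At most $m$ disjoint concave chains on $m$ curves have $O(m^{3/2+\eps})$ vertices in total.
\end{corollary}

\subsection{Chains on Parabolas}
For parabolas we stop the recursion earlier, and finish with Dey's argument~\cite{Dey} in its pseudo-segment form~\cite{TT,Chan}. We include a proof of the version that we need.

\begin{lemma}\label{lem:dey}
A bundle of size $z$ whose arcs are pseudo-segments has $O(z^{4/3+\eps})$ vertices.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:pseudo}(a), it suffices to prove the bound $O(z^{4/3})$ when the arcs lie on distinct pseudo-lines. By part (b), it then suffices to show that the vertices form $O(z^2)$ diamonds.

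Prolong each chain by two rays, along its first and last pseudo-lines. Suppose a chain uses $e_1,e_2,\dots$ in this order. To the right of the vertex $e_i\cap e_{i+1}$ we have $e_1>\dots>e_{i+1}$, and to its left we have $e_i<e_{i+1}<\cdots$. In particular, the chain is the lower envelope of its pseudo-lines.

Let $(u,v)$ be a diamond, where $u$ is a vertex of a chain $U$ and lies to the left of the vertex $v$ of a chain $V$. Then $V$ passes strictly below $u$, and $U$ passes strictly below $v$. So $U\ne V$, and the chains meet in the open time interval between $u$ and $v$.

We claim that, for fixed $(U,V)$, these intervals are disjoint. Suppose that those of $(u,v)$ and $(u',v')$ overlap. If $u=u'$ then $v=v'$, because the wedges of two vertices of $V$ are disjoint to the left of both. So let $u$ precede $u'$, and let $g$ be the pseudo-line on which $U$ arrives at $u'$. Then $u$ is on or below $g$, the vertex $v$ is above $g$, and $v'$ is below $g$.
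\begin{itemize}
\item If $v$ precedes $v'$, the pseudo-line arriving at $v'$ is below, above, and below $g$ at the times of $u'$, $v$, and $v'$.
\item If $v'$ precedes $v$, the pseudo-line leaving $v'$ is below, above, and below $g$ at the times of $u$, $u'$, and $v'$. For the first of these, note that it is then no higher than the pseudo-line arriving at $v$, which passes below $u$.
\end{itemize}
In both cases two pseudo-lines cross twice, which proves the claim.

Charge each diamond to the first meeting point of $U$ and $V$ in its interval. Just before that point, each of the two chains follows an arc or a prolonging ray. This pair of objects determines the point and, by disjointness, both chains. There are $O(z^2)$ such pairs.
\end{proof}

\begin{lemma}\label{lem:parabolas}
At most $m$ disjoint concave chains on $m$ parabolas have $O(m^{40/27+\eps})$ vertices in total.
\end{lemma}
\begin{proof}
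Apply Lemma~\ref{lem:rec} with $\mu=m^{1/9}$, and cut the bundles at the points given by Theorem~\ref{thm:cz}. Each point affects at most two arcs in all. Hence the total size and the number of lost vertices are $O(m^{13/9+\eps})$.

A vertical line meets $O(\mu)$ arcs and chains of one bundle. So vertical lines divide a bundle of size $z>\mu$ into $O(z/\mu)$ bundles of size $O(\mu)$. By Lemma~\ref{lem:dey}, a bundle of any size $z$ thus has $O(z\mu^{1/3+\eps})$ vertices. Summing gives the exponent $13/9+1/27=40/27$.
\end{proof}

We now apply Observation~\ref{obs:chains}, with Corollary~\ref{cor:chains} or Lemma~\ref{lem:parabolas}, in each epoch of Lemma~\ref{lem:epoch}.

\begin{theorem}\label{thm:upper}
The EMST of $n$ points moving in $\R^d$ along polynomial trajectories of bounded degree undergoes $O(n^{5/2+\eps})$ swaps. If the motion is linear, it undergoes $O(n^{67/27+\eps})$ swaps.
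\end{theorem}

\section{Lower Bound on the Number of Changes}\label{sec:lower}
We construct min-max formulas with many breakpoints, and then turn them into moving points.

\subsection{Formulas with Many Grids}
A \textit{formula} $F$ is a rooted tree whose internal nodes are $\min$ and $\max$ gates of any fan-in, and whose leaves are lines, that is, affine functions of $t$. Different leaves are different objects, even if their lines coincide. We write $|F|$ for the number of leaves.

To \textit{reduce} $F$ at a point $p$, replace each leaf that passes above $p$ by $+\infty$ and each leaf that passes below $p$ by $-\infty$, and regard the other leaves as independent variables. The point $p$ is a \textit{valley with leaves $a,b$} if the reduced formula computes $\max(a,b)$ and the two leaves have different slopes. Valleys lie on the graph of $F$. They are stable: after a small perturbation of all leaves, $F$ is still the maximum of $a$ and $b$ near $p$, and their new crossing is a valley.

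Fix $\ell\ge2$ and $k=2^\ell$. A \textit{grid} consists of $k$ equally spaced \textit{red} leaves of some slope $a\in[k]$ and $k$ equally spaced \textit{blue} leaves of slope $a+1$, such that every red-blue crossing is a valley with those two leaves.

\begin{lemma}\label{lem:H}
There is a formula $H$ of depth $O(\ell)$ with $|H|\le5k^\ell$, whose slopes are integers in $[-2k,2k]$, and which has $k^{\ell-1}/4$ grids with disjoint sets of leaves.
\end{lemma}
\begin{proof}
We build $H_0,\dots,H_\ell$. The slopes of $H_i$ are integers of absolute value at most $k+i$. It has $(2k)^i$ marked valleys, and the two slopes at each of them are consecutive multiples of $\Delta=k/2^i$ in $[0,k]$. We start with $H_0=\max(0,kt)$.

Given $H_i$ with $i<\ell$, choose $\eta>0$ small and then $\theta>0$ much smaller. For $j\in[k]$, let $H_{i,j}$ be a copy of $H_i$ in which each leaf of slope $q\Delta$, $q\in\mathbb{Z}$, is raised by $(-1)^qj\theta\Delta/2$. For a marked valley $v=(x_v,y_v)$, let $c_v$ be the average of its two lines, and put
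\[
C_v=\min\bigl(c_v+\theta\Delta/8,\ \ y_v+\eta-(k+i+1)|t-x_v|\bigr).
\]
This is a minimum of three leaves, and we call the first one the \textit{cap} of $v$. Let $H_{i+1}$ be the maximum of $\min_jH_{i,j}$ and all the $C_v$.

Since $H_i$ is $(k+i)$-Lipschitz and $\eta$ is small, $C_v$ passes strictly below all the other marked valleys. Thus, if $v$ has slopes $q\Delta$ and $(q+1)\Delta$, then for $|t-x_v|\le k\theta$,
\[
H_{i+1}(t)=c_v(t)+\frac\Delta2\max\Bigl(\frac\theta4,\ \min_{j\in[k]}\bigl|t-x_v-(-1)^qj\theta\bigr|\Bigr).
\]
So there are $k$ \textit{left} valleys, at $t=x_v+(-1)^qj\theta-\theta/4$, with slopes $q\Delta$ and $(q+\frac12)\Delta$. There are also $k$ \textit{right} valleys, at $t=x_v+(-1)^qj\theta+\theta/4$, with slopes $(q+\frac12)\Delta$ and $(q+1)\Delta$. Each has the cap and a leaf of $H_{i,j}$ as its leaves. We mark all of them.

Let $H=H_\ell$. The recurrence $|H_{i+1}|=k|H_i|+3(2k)^i$ gives $|H|=k^\ell(2+3(2^\ell-1)/k)\le5k^\ell$.

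Finally, take one of the $(2k)^{\ell-2}=k^{\ell-1}/4$ marked valleys $v$ of $H_{\ell-2}$, with slopes $4q$ and $4q+4$. Its $k$ left valleys are equally spaced along its cap. The right valleys of these are the $k^2$ crossings of their $k$ caps, of slope $4q+1$, with the $k$ copies of the cap of $v$, of slope $4q+2$. These leaves form a grid, and different $v$ use different leaves.
\end{proof}

\subsection{Multiplying the Gains}
The formula $H$ has $\Omega(k)$ valleys per leaf. Our next step multiplies the number of valleys per leaf of another formula by almost $k$, provided its valleys have an additive structure.

An \textit{$i$-system} of $F$ is a set of valleys, partitioned into \textit{blocks}, such that no leaf belongs to valleys of two blocks and each block has the following properties.
\begin{itemize}
\item[(S1)] There are $\alpha<\alpha'$ such that each valley has a leaf of slope $\alpha$, called red, and a leaf of slope $\alpha'$, called blue.
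\item[(S2)] There are reals $x_0,g_1,\dots,g_{2i}$, with the $g_l$ linearly independent over $\mathbb{Q}$, such that each valley has abscissa $x_0+\ip{\bv}$ for some $\bv\in[k]^i\times[2k^2]^i$. Here $\ip{\bv}=\sum_lv_lg_l$. The red leaf of the valley determines the last $i$ entries of $\bv$.
\end{itemize}

\begin{lemma}\label{lem:product}
Let $K=4k^3$, and let $F$ have an $i$-system with $V$ valleys. Then there is a formula $F'$ with $|F'|=(3K)^{2i}|H||F|$ that has an $(i+1)$-system with $2^{-i}K^{2i}(k^{\ell+1}/4)V$ valleys. Its depth exceeds that of $F$ by $O(\ell)$.
\end{lemma}
\begin{proof}
We choose small positive numbers $\theta$, $\eta$, and $\delta$ in this order, each sufficiently small in terms of everything before it.

\textit{Construction.}
For each leaf $h(t)=a_ht+b_h$ of $H$ and each $\bj\in J=\{-K,\dots,2K-1\}^{2i}$, we make a copy $F_{h,\bj}$ of $F$. Leaves outside the blocks are unchanged. For a block, let $\mathbf{c}=(1,(\alpha+\alpha')/2)$, and modify its leaves in three steps.
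\begin{enumerate}
\item Apply the affine map $(t,y)\mapsto(t,y)+\theta\bigl(\ip{\bj}+a_h(t-x_0)\bigr)\mathbf{c}$ to all of them.
\item Lower the blue leaves by $\eta$.
\item Translate the red leaves by $\delta\theta b_h\mathbf{c}$.
\end{enumerate}
We obtain $F'$ from $H$ by replacing each leaf $h$ with $\Phi_h=\min_{\bj\in J}F_{h,\bj}$. The size and depth are as stated. We denote by $(e,h,\bj)$ the copy of the leaf $e$ in $F_{h,\bj}$.

\textit{Valleys.}
Let $p$ be a valley of the system, with index $\bv$ and red leaf $e$. By stability, each $F_{h,\bj}$ is the maximum of its copies of the two leaves of $p$ in a neighborhood of $p$. After Step~1, these two copies cross at $p+\theta\ip{\bj+a_h\bv}\mathbf{c}$. Everywhere else their maximum lies strictly above the line $p+\R\mathbf{c}$, because the slope of $\mathbf{c}$ is between theirs.

Fix $\bu\in[K]^{2i}$ and put $p_\bu=p+\theta\ip{\bu}\mathbf{c}$. Since $|a_hv_l|<K$, the vector $\bu-a_h\bv$ lies in $J$. By linear independence, it is the only $\bj$ for which the crossing is $p_\bu$. So, after Step~2, the formula $\Phi_h$ reduces at $p_\bu$ to the single leaf $(e,h,\bu-a_h\bv)$. This leaf has direction $(1,\alpha)+\theta a_h\mathbf{c}$. After Step~3, it is exactly the image of the line $h$ under the map
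\[
B(t,y)=p_\bu+\delta t\,(1,\alpha)+\delta\theta y\,\mathbf{c},
\]
which does not depend on $h$. The map $B$ preserves orientation and keeps every line $h$ directed to the right. Hence a point is above $h$ if and only if its image is above $B(h)$.

Let $q$ be a valley of $H$ with leaves $h,h'$. For small $\delta$, the point $B(q)$ is so close to $p_\bu$ that all leaves that missed $p_\bu$ after Step~2 pass on the same side of $B(q)$. Therefore $B(q)$ is a valley of $F'$, with leaves $(e,h,\bu-a_h\bv)$ and $(e,h',\bu-a_{h'}\bv)$. Different triples $(p,\bu,q)$ give different valleys.

\textit{Blocks.}
We keep the triples in which $q$ belongs to a grid and $u_l\bmod2k^2<k^2$ for all $l\le i$. Their number is as stated. We put two of them in the same block if they agree in the leaf $e$, in the grid, in $\lfloor u_l/(2k^2)\rfloor$ for $l\le i$, and in $u_l$ for $l>i$.

A leaf $(e,h,\bj)$ of a kept valley determines all these data. Indeed, $h$ determines the grid. For $l>i$ we have $u_l=j_l+a_hv_l$, and $e$ determines $v_l$. For $l\le i$ we have $0\le a_hv_l<k^2$, so $j_l$ differs from $2k^2\lfloor u_l/(2k^2)\rfloor$ by less than $k^2$. Thus different blocks have disjoint leaves.

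Consider a new block, whose grid has slopes $a$ and $a+1$. Property (S1) holds because the slope of $(1,\alpha)+\theta a\mathbf{c}$ increases with $a$. The valleys of the grid have the form
\[
q=q_0+rb\,(1,a)+r'b'\,(1,a+1),\qquad r,r'\in[k],
\]
where $b,b'\ne0$ are fixed and the red leaf determines $r'$. Put $\bj=\bu-a\bv$. The last $i$ entries of $\bv$ and of $\bj$ are constant on the block. So, up to an additive constant, the abscissa of $B(q)$ is
\[
\sum_{l\le i}v_l(1+\theta a)g_l+r\,\delta b(1+\theta a)+\sum_{l\le i}j_l\,\theta g_l+r'\,\delta b'(1+\theta(a+1)).
\]
The coefficients $v_1,\dots,v_i,r$ lie in $[k]$. Each of $j_1,\dots,j_i,r'$ ranges over at most $2k^2$ consecutive integers, and is determined by the red leaf $(e,h,\bj)$. We may choose $\theta$ and $\delta$ algebraically independent over the field generated by all the numbers $g_l,b,b'$. Comparing the coefficients of $1,\theta,\delta,\delta\theta$ then shows that the $2i+2$ new generators are linearly independent over $\mathbb{Q}$. This proves (S2).
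\end{proof}

\begin{corollary}\label{cor:formula}
For every large $\ell$ there is a formula of depth $O(\ell^2)$ with $N=2^{O(\ell^3)}$ leaves and $N2^{\Omega(\ell^2)}$ valleys.
\end{corollary}
\begin{proof}
The valley of $\max(t,-t)$ is a $0$-system. Apply Lemma~\ref{lem:product} for $i=0,\dots,\lfloor\ell/10\rfloor-1$. Each step multiplies the number of leaves by $2^{O(\ell^2)}$. It multiplies the number of system valleys per leaf by at least $18^{-i}k/20$, which is at least $2^{\ell/2}$ for large $\ell$.
\end{proof}

\subsection{From Formulas to Moving Points}
The \textit{network} of $F$ is a series-parallel multigraph with two terminals. A leaf is an edge, a $\min$ gate is a series composition, and a $\max$ gate is a parallel composition. The weight of an edge is the negative of its leaf. By stability, we may perturb the leaves into general position.

\begin{observation}\label{obs:valley}
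Every valley of $F$ is a swap of the minimum spanning tree of the network.
\end{observation}

Indeed, at a valley with leaves $a,b$, the lighter edges do not connect the terminals, but adding either $a$ or $b$ does. So $a$ and $b$ join the same two components of the lighter edges, and the tree contains exactly the lighter of the two. With Corollary~\ref{cor:formula}, this gives series-parallel graphs with $m$ edges, linear weights, and $m2^{\Omega(\log^{2/3}m)}$ swaps.

\begin{lemma}\label{lem:realize}
Let $F$ have $N$ leaves, depth $\kappa\ge1$, and $V$ valleys. If $n$ exceeds a suitable constant times $N\kappa^2$, then there are $n$ linearly moving points in the plane whose EMST undergoes $\Omega(n^2V/(N\kappa^3))$ swaps.
\end{lemma}
\begin{proof}
\textit{Drawing.}
Insert gates of fan-in one so that all leaves have depth $\kappa$. We draw the network as a subgraph of the square lattice, with \textit{leaf edges} and \textit{wires}, such that contracting the wires gives the network. Each subformula occupies a box whose top and bottom rows are wire paths that represent its terminals. A leaf is one vertical edge.

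For a gate, place the boxes of its children side by side, and add one column on the right and new top and bottom rows. For a parallel composition, wire the top and bottom rows of each child to the new top and bottom rows. For a series composition, wire the new top row to the top row of the first child. Then join the bottom rows of the first and second children, the top rows of the second and third, and so on. Wire the remaining terminal of the last child to the new bottom row through the extra column.

The drawing has $2\kappa+2$ rows and at most $N(\kappa+1)$ columns. Let $X=\lfloor cn/\kappa\rfloor$ for a small constant $c$, and place $\Omega(X/(N\kappa))$ disjoint copies of the drawing in the columns $0,\dots,X-1$. Scale the lattice by a factor of $10$.

\textit{Points.}
Put stationary points at spacing $1/2$ along all drawn edges. On a leaf edge with midpoint $o$ and weight $at+b$, delete the point $o$, and move the point $o+(0,1)$ to
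\[
o+\Bigl(-\theta a/2,\ \sqrt{1+\theta^2b-\theta^2a^2/4}\Bigr),
\]
where $\theta>0$ is small. Add the moving points $(10i+t,\,10j+5)$ for integers $-X\le i<X$ and $0\le j\le2\kappa$. There are $O(X\kappa)$ points, which is at most $n$ for small $c$. Add distant points to reach exactly $n$.

\textit{Swaps.}
Fix a bounded open interval $I$ that contains the abscissae of all valleys. Consider a time $t=10\phi+\theta x$, with $\phi\in[X]$ and $x\in I$. Each leaf edge then has a moving point at $o+(\theta x,0)$. The squared distance from it to the displaced point is
\[
1+\theta^2(x^2+ax+b).
\]
Call this pair of points a \textit{gap}. The gaps are ordered by length exactly as the network edges are ordered by weight at $x$.

Join all pairs of points at distance at most $0.6$. For small $\theta$, the components are the vertices of the networks, together with points at distance more than $4$ from all drawn edges. Apart from the gaps, whose lengths are close to $1$, any two points in different components are at distance more than $1.4$. By Kruskal's algorithm, the gaps in the EMST are therefore exactly the edges of the minimum spanning trees of the networks.

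By Observation~\ref{obs:valley}, each choice of $\phi$, a copy, and a valley makes a gap enter the EMST. Each such entry is witnessed by strict inequalities at two nearby times, so it survives a small perturbation of the motions into general position. The number of entries is $\Omega(X\cdot X/(N\kappa)\cdot V)$.
\end{proof}

Take $\ell=\Theta(\log^{1/3}n)$ in Corollary~\ref{cor:formula}, small enough that $N\le\sqrt n$. The factor $\kappa^3=O(\ell^6)$ is negligible compared with $2^{\Omega(\ell^2)}$, and we obtain the main result of this section.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that, for every large $n$, some set of $n$ linearly moving points in the plane has an EMST that undergoes at least $n^22^{c\log^{2/3}n}$ swaps.
\end{theorem}

\section{Kinetic EMST}\label{sec:kds}
The $m$ weight curves of an epoch may cross $\Theta(m^2)$ times. We first show how to find the swaps without examining every crossing, and then we assemble the KDS.

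\subsection{Computing the Swaps of a Graph}
The following lemma is essentially the cycle elimination theorem of~\cite{AS,SZ}, made constructive in~\cite{AAEZ}. It also follows quickly from Section~\ref{sec:upper}.

\begin{lemma}\label{lem:order}
Given $m$ curves, in $O(m^{3/2+\eps})$ expected time we can find a set $Q$ of $O(m^{3/2+\eps})$ points with the following property. The arcs obtained by cutting at $Q$ have a linear order in which, at every crossing, the steeper arc is the larger.
\end{lemma}
\begin{proof}
Run the recursion of Lemma~\ref{lem:rec} with no chains and with $\mu=1$, and let $Q$ contain all the cut points. Since $D$ is constant, Theorem~\ref{thm:guth} lets us split a bundle in near-linear expected time. Order the arcs by their height at the root, then by class, and within a class recursively; arcs in no class come last among those of their height. Given two crossing arcs, apply Lemma~\ref{lem:split}(ii) to the deepest bundle that contains both.
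\end{proof}

Let $G$ be a graph with $m$ weight curves. The \textit{status} of an edge at a point of its curve says whether the edge is in the minimum spanning forest at that time, that is, whether its endpoints are disconnected in the graph of lighter edges. For a trapezoid $\tau$, form $G_\tau$ by contracting the edges whose curves pass entirely below $\tau$, deleting those that pass entirely above it, and removing isolated vertices. At points of $\tau$, statuses in $G$ and in $G_\tau$ agree. Hence the two graphs have the same swaps inside $\tau$.

A \textit{walk} follows either one of the curves or a path that crosses each curve $O(1)$ times. If the graph has $\mu$ edges, the set of edges below the current point undergoes $O(\mu)$ insertions and deletions, all known in advance. We keep a spanning forest of this set that is maximum with respect to deletion times, using link-cut trees~\cite{ST}. This gives the status of every edge met by the walk, in $O(\mu\log\mu)$ time and $O(\mu)$ space. In particular, a walk along a curve finds all swaps on that curve.

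\begin{lemma}\label{lem:offline}
All swaps of $G$ can be computed in $O(m^{7/4+\eps})$ expected time and $O(m^{3/2+\eps})$ space.
\end{lemma}
\begin{proof}
Compute $Q$. We process trapezoids $\tau$ recursively, each with $G_\tau$ and $Q\cap\tau$, starting with the whole plane. If $G_\tau$ has constant size, we use brute force. Otherwise, a walk just inside the boundary of $\tau$, with the offset and the points at infinity treated symbolically, gives the status of each maximal arc in $\tau$ at both of its ends.

If $Q\cap\tau=\emptyset$ and each arc has the same status at both ends, we stop. To justify this, suppose that $\tau$ contains a swap. Among the arcs involved in swaps in $\tau$, take one that is largest in the order of Lemma~\ref{lem:order}. It is the steeper arc at each of its swaps, so it leaves the forest and never enters it. Its end statuses differ, which is a contradiction.

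If we do not stop, then $\tau$ contains a point of $Q$ or a swap. We subdivide $\tau$ by Theorem~\ref{thm:tools}(a) with a sample of large constant size, resampling until the bound holds. We find the swaps on the sampled curves by walks, and recurse in the new trapezoids. By general position, no other swap lies on a vertical wall.

Consider a level of the recursion at which the bound on the number of edges is $m/r$. It has $O(r^{2+\eps})$ trapezoids. The subdivided trapezoids of the previous level are disjoint, so by Corollary~\ref{cor:chains} it also has $O(m^{3/2+\eps})$ trapezoids. Apart from $O(|Q|)$ time for distributing $Q$, the level costs
\[
O\bigl(\min\{r^{2+\eps},m^{3/2+\eps}\}\cdot(m/r)\log m\bigr)=O(m^{7/4+\eps}).
\]
There are $O(\log m)$ levels, and a depth-first traversal gives the space bound.
\end{proof}

\begin{lemma}\label{lem:small}
The swaps of $G$ can be reported in order of time in $O(m^{27/14+\eps})$ expected time and $O(m)$ space.
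\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:tools}(a) with $r=\lceil m^{3/7}\rceil$, checking the sample in $O(r^2m)$ time. Cut the time axis at every $r$-th crossing of the sample. This gives $O(r)$ slabs, each of which meets $O(r)$ trapezoids.

A \textit{pass} over a slab walks along the $r$ sampled curves. It also builds $G_\tau$ from $G$ and applies Lemma~\ref{lem:offline} to it, for each trapezoid $\tau$ of the slab in turn, discarding the swaps outside $\tau$. It retains only the $m$ earliest unreported swaps of the slab. A pass takes expected time $O(r(m+(m/r)^{7/4})m^\eps)=O(m^{10/7+\eps})$. It uses $O(m)$ space, since $r^2$ and $(m/r)^{3/2}$ are $O(m^{6/7})$. Each pass either reports $m$ swaps or finishes a slab, so by Corollary~\ref{cor:chains} there are $O(m^{1/2+\eps})$ passes.
\end{proof}

\subsection{Maintaining the EMST}
It remains to produce the graphs of the epochs.

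\begin{lemma}\label{lem:yao}
The changes to the Yao graph can be reported in order of time (a) in $O(n^{5/2+\eps})$ time and $O(n^{3/2})$ space, or (b) in $O(n^{3-1/(d(s+1))+\eps})$ expected time and $O(n)$ space.
\end{lemma}
\begin{proof}
A priority queue holds the next change for each point and cone.

(a) For each point and cone, store the next $\lceil\sqrt n\rceil$ changes. When they run out, recompute the whole lower envelope in $O(n^{1+\eps})$ time~\cite{SA}. This happens $O(n^{3/2+\eps})$ times in all.

(b) Regard the trajectories as points of $\R^{d(s+1)}$, rank them randomly, and apply Theorem~\ref{thm:tools}(b). Fix $p$, a cone, and the current neighbor $q$ in that cone; if the cone is empty, regard $q$ as infinitely far away. For a trajectory $q'$, let $t(q')$ be the infimum of the future times at which $q'$ is in the cone and strictly closer to $p$ than $q$ is. The condition $t(q')<t_1$ is semialgebraic of constant complexity.

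Start with $t_1$ equal to the time at which $q$ leaves the cone, or $\infty$. Repeatedly find the $q'$ of least rank with $t(q')<t_1$, and set $t_1=t(q')$. The final value is the time of the next change. The points found are prefix minima in a random order, so the expected number of queries is $O(\log n)$. The neighbor at the start, or just after a change, is found in the same way, with distances in place of times. The bound now follows from Lemma~\ref{lem:epoch}.
\end{proof}

The KDS stores the current tree and a queue of upcoming swaps. At the start of an epoch, it advances the procedure of Lemma~\ref{lem:yao} to the end of that epoch, which yields a graph with $O(n)$ edges. It fills the queue either all at once by Lemma~\ref{lem:offline}, or one pass at a time by Lemma~\ref{lem:small}. Its events are the swaps and the $O(n^{3/2+\eps})$ times at which the queue is refilled. Summing over the $O(n^{1+\eps})$ epochs gives the following.

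\begin{theorem}\label{thm:kds}
The EMST of $n$ points moving in $\R^d$ along polynomial trajectories of degree at most $s$ can be maintained with $O(n^{5/2+\eps})$ events, using either
\begin{itemize}
\item[(a)] $O(n^{3/2+\eps})$ space and $O(n^{11/4+\eps})$ total expected time, or
\item[(b)] $O(n)$ space and $O(n^{3-\xi+\eps})$ total expected time, where $\xi=1/\max\{14,\,d(s+1)\}$.
\end{itemize}
Initialization takes $O(n^{2+\eps})$ expected time, and it is repeated if a flight plan changes.
\end{theorem}

\section{Discussion and Open Problems}\label{sec:open}
We have shown that the worst-case number of changes to the EMST lies between $n^22^{\Omega(\log^{2/3}n)}$ and $O(n^{5/2+\eps})$. So the EMST can change more often than the Yao graph and the nearest neighbor graph, by more than any polylogarithmic factor.

We have not found the tight bound, and we have neither proved nor refuted a bound of $O(n^{2+\eps})$. By Lemma~\ref{lem:realize}, such a bound would imply that every formula with $N$ leaves and polylogarithmic depth has $O(N^{1+\eps})$ valleys. For that question we know only Dey's bound of $O(N^{4/3})$. In the other direction, the proof of Lemma~\ref{lem:parabolas}, with $\mu=m^{3-2\rho}$, turns any pseudo-segment cutting exponent $\rho\le3/2$ into the exponent $2+\rho/3$ for the EMST.

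Our data structures rely on looking ahead. Unlike the KDS of~\cite{RAKWZ}, they pay heavily for preprocessing and for a change of flight plan. Finding a compact, responsive, and local KDS for the EMST with subcubic total cost remains open.

\begin{thebibliography}{99}\small
\bibitem{AAEZ} P.K. Agarwal, B. Aronov, E. Ezra, J. Zahl. An efficient algorithm for generalized polynomial partitioning and its applications. SIAM J. Comput. 50 (2021).
\bibitem{AEGH} P.K. Agarwal, D. Eppstein, L.J. Guibas, M.R. Henzinger. Parametric and kinetic minimum spanning trees. FOCS 1998.
\bibitem{AMS} P.K. Agarwal, J. Matou\v{s}ek, M. Sharir. On range searching with semialgebraic sets II. SIAM J. Comput. 42 (2013).
\bibitem{AS} B. Aronov, M. Sharir. Almost tight bounds for eliminating depth cycles in three dimensions. Discrete Comput. Geom. 59 (2018).
\bibitem{BGH} J. Basch, L.J. Guibas, J. Hershberger. Data structures for mobile data. J. Algorithms 31 (1999).
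\bibitem{Chan} T.M. Chan. On levels in arrangements of curves. Discrete Comput. Geom. 29 (2003).
\bibitem{Chan2} T.M. Chan. On levels in arrangements of curves, II: A simple inequality and its consequences. Discrete Comput. Geom. 34 (2005).
\bibitem{CZ} T.M. Chan, D.W. Zheng. Cutting circles and parabolas into fewer pseudosegments. arXiv:2612.08300 (2026).
\bibitem{Cla} K.L. Clarkson. New applications of random sampling in computational geometry. Discrete Comput. Geom. 2 (1987).
\bibitem{Dey} T.K. Dey. Improved bounds for planar $k$-sets and related problems. Discrete Comput. Geom. 19 (1998).
\bibitem{Ele} G. Elekes. Sums versus products in number theory, algebra and Erd\H{o}s geometry. In: Paul Erd\H{o}s and his Mathematics II (2002).
\bibitem{ESZ} J.S. Ellenberg, J. Solymosi, J. Zahl. New bounds on curve tangencies and orthogonalities. Discrete Analysis (2016).
\bibitem{Epp} D. Eppstein. A stronger lower bound on parametric minimum spanning trees. Algorithmica 85 (2023).
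\bibitem{Gus} D. Gusfield. Bounds for the parametric minimum spanning tree problem. Proc. West Coast Conf. on Combinatorics, Graph Theory and Computing (1979).
\bibitem{Guth} L. Guth. Polynomial partitioning for a set of varieties. Math. Proc. Cambridge Philos. Soc. 159 (2015).
\bibitem{KTI} N. Katoh, T. Tokuyama, K. Iwano. On minimum and maximum spanning trees of linearly moving points. Discrete Comput. Geom. 13 (1995).
\bibitem{MT} A. Marcus, G. Tardos. Intersection reverse sequences and geometric applications. J. Combin. Theory Ser. A 113 (2006).
\bibitem{MP} J. Matou\v{s}ek, Z. Pat\'akov\'a. Multilevel polynomial partitions and simplified range searching. Discrete Comput. Geom. 54 (2015).
\bibitem{RAKWZ} Z. Rahmati, M.A. Abam, V. King, S. Whitesides, A. Zarei. A simple, faster method for kinetic proximity problems. arXiv:1311.2032 (2013).
\bibitem{SA} M. Sharir, P.K. Agarwal. Davenport-Schinzel Sequences and Their Geometric Applications. Cambridge University Press (1995).
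\bibitem{SS} M. Sharir, S. Smorodinsky. Extremal configurations and levels in pseudoline arrangements. WADS 2003.
\bibitem{SZ} M. Sharir, J. Zahl. Cutting algebraic curves into pseudo-segments and applications. J. Combin. Theory Ser. A 150 (2017).
\bibitem{ST} D.D. Sleator, R.E. Tarjan. A data structure for dynamic trees. J. Comput. Syst. Sci. 26 (1983).
\bibitem{TT} H. Tamaki, T. Tokuyama. A characterization of planar graphs by pseudo-line arrangements. Algorithmica 35 (2003).
\bibitem{Toth} G. T\'oth. Point sets with many $k$-sets. Discrete Comput. Geom. 26 (2001).
\bibitem{Yao} A.C. Yao. On constructing minimum spanning trees in $k$-dimensional spaces and related problems. SIAM J. Comput. 11 (1982).
\end{thebibliography}
\end{document}
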